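\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Oct}{\mathbb{O}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ind}{\mathrm{ind}}

\begin{document}

\title[Zoll manifolds]{BV structures and Pontryagin classes of Zoll manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

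\begin{abstract}
We prove that the Rabinowitz loop homology of a Zoll manifold is isomorphic, as a BV algebra over any field, to that of its model rank one symmetric space. This was conjectured by Cieliebak, Oancea and Shelukhin. We then follow the circle action beyond the BV operator and prove that a Zoll manifold modelled on $\C P^d$ has the Pontryagin classes of $\C P^d$. As an application, such manifolds fall into finitely many diffeomorphism types for each $d\ge 3$, and every Zoll manifold of dimension six is diffeomorphic to a rank one symmetric space. This answers a question of Besse in that dimension.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}

This paper applies string topology to a classical subject in Riemannian geometry. A closed connected Riemannian manifold of dimension $n\ge 2$ is called \emph{Zoll}, or an \emph{SC-manifold}, if all its geodesics are simple closed curves of the same length. The compact rank one symmetric spaces (CROSS) $S^n$, $\R P^n$, $\C P^d$, $\H P^d$, $\Oct P^2$ are Zoll. By a theorem of Bott and Samelson, every Zoll manifold has the integral cohomology ring of a CROSS, called its \emph{model}. We \emph{compute} the BV algebra which string topology attaches to a Zoll manifold, and we \emph{determine} its Pontryagin classes when the model is $\C P^d$.

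Two open problems ask how much a Zoll manifold has in common with its model. The older one appears in Besse's book~\cite[Question~7.72]{Besse}:
\begin{center}
\emph{Is every Zoll manifold diffeomorphic to a CROSS?}
\end{center}
The more recent one concerns the Rabinowitz loop homology $\wh\H_*\Lambda$ of~\cite{CHO}, which combines the homology and the cohomology of the free loop space $\Lambda$. Cieliebak, Oancea and Shelukhin~\cite[\S3.4]{COS} conjectured that this BV algebra depends only on the model. They proved this for the graded algebra associated to the length filtration. Our first result settles their conjecture.

{\bf Theorem~A.} {\it (Theorem~\ref{thm:BV}) Over any field, a Zoll manifold and its model have isomorphic Rabinowitz loop homology BV algebras.}

The main cases are $\H P^d$ and $\Oct P^2$, where the homotopy type of the manifold is not known. Here we use the idea of Latschev and Oancea~\cite{LO} that the BV operator is constrained by the coproduct as well as by the product. On $\wh\H_*\Lambda$ this constraint is their \emph{BV Frobenius relation}, which says that the BV operator is self-adjoint for the Frobenius pairing. The pairing exchanges positive and negative length, so the relation compares the circle action on different levels of the length filtration. In~\S\ref{sec:BV} it fixes the one structure constant that the shortest loops leave undetermined.

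The proof shows that the BV algebra of a Zoll manifold carries no information about the tangent bundle. However, the BV operator records the circle action only to first order. In~\S\S\ref{sec:first}--\ref{sec:pontryagin} we keep the strategy of propagating the circle action from one level to the next, and we apply it to integral equivariant cohomology. The outcome is a restriction on the smooth structure.

{\bf Theorem~B.} {\it (Theorem~\ref{thm:pontryagin}) Let $M$ be a Zoll manifold modelled on $\C P^d$, and let $h$ generate $H^2(M;\Z)$. Then the total Pontryagin class of $M$ is $(1+h^2)^{d+1}$.}

The relation between consecutive levels is now a recursion for their Thom classes (Proposition~\ref{prop:recursion}), which takes the place of the BV Frobenius relation. It implies that a homotopy equivalence $M\to\C P^d$ preserves the length filtration in equivariant cohomology, torsion included. Restricting to triple covers, we find that certain equivariant Euler classes of negative bundles agree for $M$ and for $\C P^d$. For geodesics covered $3^r$ times this gives congruences between Pontryagin classes modulo roughly $3^r$, and we let $r$ tend to infinity.

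For each $d\ge3$ there are infinitely many smooth manifolds homotopy equivalent to $\C P^d$, distinguished by their Pontryagin classes~\cite{Hsiang}. Theorem~B excludes all but finitely many of them.

{\bf Theorem~C.} {\it (Theorem~\ref{thm:Besse}) (i) For each $d\ge 3$, the Zoll manifolds modelled on $\C P^d$ fall into finitely many diffeomorphism types.

(ii) Every Zoll manifold of dimension $6$ is diffeomorphic to $S^6$, $\R P^6$ or $\C P^3$.}

We do not answer Besse's question in general. A finite ambiguity remains for $\C P^d$ with $d\ge4$, and we prove nothing about the smooth structure when the model is a sphere, $\H P^d$ or $\Oct P^2$.

Appendix~\ref{app:3adic} contains the elementary $3$-adic computation used in the proof of Theorem~B.

{\bf Relation to other work.} For the models themselves, the BV algebra $\wh\H_*\Lambda$ is computed in~\cite{COS}, on the basis of earlier computations in loop homology such as~\cite{Hepworth,CM}. It is also observed there that Theorem~A is immediate for $\R P^n$, and should follow from homotopy invariance for spheres and $\C P^d$.

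Diffeomorphism results are known for the smaller class of Blaschke manifolds, see McKay~\cite{McKay} and Kramer--Stolz~\cite{KS}. Those proofs use the cut locus, over which the Zoll condition gives no control. We know of no earlier determination of the Pontryagin classes of Zoll manifolds modelled on $\C P^d$ for $d\ge 3$. The cohomology ring of the space of geodesics (Lemma~\ref{lem:B}) belongs to the circle of ideas in the work of Yang~\cite{Yang} and Reznikov~\cite{Reznikov} on volumes.

Three tools in the proof of Theorem~B come from elsewhere. Equivariant Morse theory on loop spaces is due to Hingston~\cite{Hingston}. The splitting of negative bundles over roots of unity is due to Bott~\cite{Bott56}. The noncommuting operators $H$ and $t$ on the cover of the loop space are those of Givental~\cite{Givental}. The idea that $p$-fold covers produce $p$-adic zeta values multiplying characteristic classes was suggested to us by the $p$-adic Gamma classes of Bai, Pomerleano and Seidel~\cite{BPS}, although we use none of their results.

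\section{Zoll manifolds and their loop spaces}\label{sec:background}

In this section we fix notation and state the results that we quote. Throughout, $M$ is a Zoll manifold of dimension $n$ whose geodesics have least period $1$.

\subsection{Topology and Morse theory}\label{ssec:morse}

\begin{theorem}[Bott, Samelson; see {\cite[Theorem~7.23]{Besse}} and {\cite[\S3.1]{COS}}]\label{thm:BS}
Either $M$ is diffeomorphic to $\R P^n$, or $M$ is simply connected with
$$
H^*(M;\Z)=\Z[h]/(h^{d+1}),\qquad \deg h=i,\qquad n=id,
$$
where $i=n,2,4,8$ for the models $S^n$, $\C P^d$, $\H P^d$, $\Oct P^2$. For the first two of these models, $M$ is homotopy equivalent to its model.
\end{theorem}

Assume that $M$ is simply connected. Let $\Lambda$ be the space of $H^1$-loops $\R/\Z\to M$, let $\ev:\Lambda\to M$ be the evaluation at $0$, and let $\Omega$ be a fiber of $\ev$. The circle acts on $\Lambda$ by rotating loops. We write $\Lambda^{<b}$ and $\Lambda^{\le b}$ for the sublevel sets of the square root of the energy.

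Let $Y$ be the unit tangent bundle of $M$, identified with the space of prime closed geodesics. The energy is Morse--Bott on $\Lambda$ and on $\Omega$. Apart from the constant loops, its critical manifolds in $\Lambda$ are
$$
Y_j=\{\gamma^j\,:\,\gamma\in Y\},\qquad j\ge1,
$$
and those in $\Omega$ are the spheres $Y_j\cap\Omega\cong S^{n-1}$. In both spaces the index is
\begin{equation}\label{eq:index}
\ind_j=j(i-1)+(j-1)(n-1),
\end{equation}
see~\cite[Chapter~7]{Besse} and~\cite[\S13]{GH}. We denote by $N_j\to Y_j$ the negative bundle. It is $S^1$-equivariant, and the pair $(\Lambda^{\le j},\Lambda^{<j})$ has the equivariant cohomology of its Thom space. The inclusion $\Lambda^{\le j}\subset\Lambda^{<j+1}$ is an isomorphism in equivariant cohomology, and $\Lambda^{<1}$ retracts equivariantly onto the constant loops.

\subsection{Rabinowitz loop homology}\label{ssec:rabinowitz}

Fix a field $\K$, and assume that $M$ is simply connected and $n\ge3$. Loop homology $\H_*\Lambda=H_{*+n}(\Lambda;\K)$ and Rabinowitz loop homology $\wh\H_*\Lambda$ are BV algebras. This means that they are graded commutative, with an operator $\Delta$ of degree $1$ and square zero which satisfies the 7-term relation. If $|\alpha|$ and $|\beta|$ are even, this relation reads
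\begin{equation}\label{eq:7term}
\Delta(\alpha\beta w)=\Delta(\alpha\beta)w+\alpha\Delta(\beta w)+\beta\Delta(\alpha w)-(\Delta\alpha)\beta w-\alpha(\Delta\beta)w-\alpha\beta\Delta w .
\end{equation}
The constant loops give a subalgebra $H^{-*}(M;\K)\subset\H_*\Lambda$ on which $\Delta$ vanishes.

\begin{theorem}[{\cite{CHO}}, see {\cite[\S2]{COS}}]\label{thm:iota}
There is a map of unital BV algebras $\iota:\H_*\Lambda\to\wh\H_*\Lambda$. Its kernel is spanned by $\chi(M)[\mathrm{pt}]$, and it is bijective in degrees $>1-n$.
\end{theorem}

\begin{theorem}[Uebele~\cite{Uebele}, see {\cite[\S3.3]{COS}}]\label{thm:Uebele}
The algebra $\wh\H_*\Lambda$ contains an invertible element $y$ of even degree $N=n+i-2$. It is a free $\K[y^{\pm1}]$-module, and its associated graded algebra for the length filtration is $\K[y^{\pm1}]\otimes H^{-*}(Y;\K)$.
\end{theorem}

\begin{theorem}[Latschev--Oancea~{\cite[Theorem~C(ii)]{LO}}]\label{thm:LO}
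$\wh\H_*\Lambda$ is an odd BV Frobenius algebra. In particular, its counit $\eps$ is a nonzero linear form on $\wh\H_{1-2n}\Lambda$ which satisfies the BV Frobenius relation
\begin{equation}\label{eq:BVFrob}
\eps(\Delta\alpha\cdot\beta)=(-1)^{|\alpha|}\eps(\alpha\cdot\Delta\beta).
\end{equation}
\end{theorem}

\section{BV algebra structure on Rabinowitz loop homology}\label{sec:BV}

In this section we prove the following result.

\begin{theorem}\label{thm:BV}
For every field $\K$, the BV algebra $\wh\H_*\Lambda$ of a Zoll manifold is isomorphic to that of its model.
\end{theorem}

\subsection{Reduction to loop homology}

\begin{lemma}\label{lem:localize}
Let $M$ and $M'$ be simply connected Zoll manifolds of dimension $n\ge3$. Every isomorphism of BV algebras $\Phi:\H_*\Lambda M\to\H_*\Lambda M'$ induces one between their Rabinowitz loop homologies.
\end{lemma}

\begin{proof}
We use $\iota$ to identify the two theories in degrees $>1-n$. Since $y$ is invertible and has positive degree, $\wh\H_*\Lambda M=\H_*\Lambda M[y^{-1}]$. Multiplication by $\Phi(y)$ is bijective on $\wh\H_*\Lambda M'$ in degrees $>1-n$. It commutes with an invertible element of positive degree, so it is bijective in all degrees. Hence $\wh\H_*\Lambda M'=\H_*\Lambda M'[\Phi(y)^{-1}]$, and $\Phi$ induces an algebra isomorphism which commutes with $\Delta$ in high degrees. Relation~\eqref{eq:7term} with $\alpha=\beta=y$ expresses $\Delta w$ in terms of $\Delta(yw)$, $\Delta(y^2w)$, $\Delta y$ and $\Delta(y^2)$. By descending induction on the degree, the isomorphism commutes with $\Delta$ everywhere.
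\end{proof}

\subsection{The quaternionic and octonionic cases}

We now assume $i\in\{4,8\}$ and $d\ge2$. We also write $h$ for the class of degree $-i$ given by the constant loops.

\begin{proposition}\label{prop:table}
(i) If $d+1\neq0$ in $\K$, then $\wh\H_*\Lambda=\K[y^{\pm1},h,z]/(h^d,z^2)$ with $|z|=-1$, and
$$
\Delta(y^kh^b)=0,\qquad \Delta(y^kh^bz)=\big(d-b+k(d+1)\big)\,y^kh^b .
$$
(ii) If $d+1=0$ in $\K$, then $\wh\H_*\Lambda=\K[y^{\pm1},h,v]/(h^{d+1},\,v^2-c\,yh^{d-1})$ with $|v|=i-1$, and
$$
\Delta(y^kh^b)=0,\qquad \Delta(y^kh^bv)=b\,y^kh^{b-1}.
$$
The constant $c\in\{0,1\}$ depends only on $i$, $d$ and $\K$.
\end{proposition}

\begin{proof}
{\it Step~1. The product.} The Euler class of $Y\to M$ is $\pm(d+1)h^d$. In case~(i), $H^*(Y;\K)$ is therefore free over $\K[h]/(h^d)$ on generators of degrees $0$ and $n+i-1$. In case~(ii) it is free over $\K[h]/(h^{d+1})$ on generators of degrees $0$ and $n-1$. Lift the odd generator to $\wh\H_*\Lambda$, multiply it by $y$, and call the result $z$, respectively $v$. By Theorem~\ref{thm:Uebele}, the monomials in the statement form a basis, with $0\le b\le d-1$ in case~(i) and $0\le b\le d$ in case~(ii).

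Since $N>n$, these monomials have distinct degrees. In case~(i), $h^d=0$ by Theorem~\ref{thm:iota}, and $z^2=0$ because no monomial has degree $-2$. In case~(ii), $h^{d+1}=0$ holds on constant loops, and $v^2$ is a multiple of $yh^{d-1}$ for degree reasons.

\smallskip
{\it Step~2. The BV operator on even classes.} The odd monomials have degrees $k'N-b'i-1$, where $0\le b'\le d-1$ in case~(i) and $-1\le b'\le d-1$ in case~(ii). If $\Delta(y^kh^b)\ne0$, then
$$
(k'-k)N=(b'-b)i+2
$$
for some $k'$ and $b'$. Since $N=(d+1)i-2$ and $i>2$, this forces $b=d$ and $b'=-1$. In that case we apply~\eqref{eq:7term} to $y^k$, $h^{d-1}$, $h$. As $\Delta(h^d)=0$, every term on the right vanishes. Thus $\Delta$ vanishes on all even classes.

By~\eqref{eq:7term}, it follows that for each $w$ the map
\begin{equation}\label{eq:derivation}
\alpha\mapsto\Delta(\alpha w)-\alpha\Delta w
\end{equation}
is a derivation on the subalgebra of even classes.

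We also note that $\Delta$ is nonzero in degree $i-1-n$. Indeed, a generator of $\pi_i(M)=\pi_{i-1}(\Omega)$ gives a class $w\in H_{i-1}(\Lambda;\K)$ for which $\ev_*\Delta w$ generates $H_i(M;\K)$.

\smallskip
{\it Step~3. Case~(i).} Apply~\eqref{eq:derivation} with $w=z$. Since each degree has dimension at most one, there are $c_0,c_1,c_2\in\K$ such that
$$
\Delta(y^kh^bz)=(c_0+bc_1+kc_2)\,y^kh^b .
$$
The identities $\Delta z=c_0$ and $\Delta(hz)=(c_0+c_1)h$ also hold in $\H_*\Lambda$. Applying~\eqref{eq:derivation} there, on the subalgebra generated by $h$, gives $\Delta(h^dz)=(c_0+dc_1)h^d$. In $\H_*\Lambda$ the class $h^d$ is a nonzero multiple of the point class, while $h^dz\in\H_{-n-1}\Lambda=0$. Hence $c_0=-dc_1$, and $\Delta(h^{d-1}z)=-c_1h^{d-1}$. This is nonzero by Step~2, so we can rescale $z$ to get $c_1=-1$ and $c_0=d$.

It remains to find $c_2$, and here we use the BV Frobenius relation. The monomial $\beta=y^{-1}h^{d-1}z$ spans $\wh\H_{1-2n}\Lambda$, so $\eps(\beta)\neq0$. We have
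$$
\Delta z\cdot\beta=d\,\beta,\qquad z\cdot\Delta\beta=(1-c_2)\,\beta .
$$
Relation~\eqref{eq:BVFrob} with $\alpha=z$ gives $d=c_2-1$, as claimed.

\smallskip
{\it Step~4. Case~(ii).} No monomial has degree $i$ or $N+i$, so $\Delta v=\Delta(yv)=0$. Writing $\Delta(hv)=c_1$, we obtain $\Delta(y^kh^bv)=c_1b\,y^kh^{b-1}$ from~\eqref{eq:derivation}. By Step~2 we have $\Delta(h^dv)\ne0$, so we can rescale $v$ to get $c_1=1$. Rescaling $y$, we then arrange $c\in\{0,1\}$.

The value of $c$ records whether a generator of $\H_{i-1}\Lambda$ has square zero. So it suffices to show that the algebra $\H_*\Lambda$ depends only on $A=\K[h]/(h^{d+1})$. This algebra is the Hochschild cohomology of the cochain algebra $C^*(M;\K)$~\cite{CJ}. By Kadeishvili's criterion~\cite{Kadeishvili}, the cochain algebra is formal if $HH^k(A,A)$ vanishes in internal degree $2-k$ for all $k\ge3$. For odd $k$ this holds by parity. For $k=2l\ge4$, the standard periodic resolution of $A$ shows that all internal degrees are at most $n-l(n+i)$, which is less than $2-2l$.
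\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BV}]
If $n=2$ or the model is $\R P^n$, then $M$ is diffeomorphic to its model. If $n\ge3$ and the model is $S^n$ or $\C P^d$, choose a homotopy equivalence to the model and orient $M$ so that it has degree one. The induced map on $\H_*\Lambda$ commutes with $\Delta$ by naturality. It preserves the product by the theorem of Cohen, Klein and Sullivan~\cite{CKS}, so Lemma~\ref{lem:localize} applies. In the remaining cases we apply Proposition~\ref{prop:table} to $M$ and to its model.
\end{proof}

\section{The circle action on the first level}\label{sec:first}

From now on the model of $M$ is $\C P^d$ with $d\ge2$, and cohomology has integer coefficients unless stated otherwise. Thus $n=2d$, the manifold $Y$ is simply connected, and
$$
\ind_j=1+(j-1)n .
$$
Let $B=Y/S^1$ be the space of oriented geodesics, with projection $\pi:Y\to B$. Let $\chi$ be the standard character of $S^1$ and $u=c_1(\chi)\in H^2_{S^1}(\mathrm{pt})$. We denote by $x$ the image of $u$ in $H^2_{S^1}(Y)=H^2(B)$.

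\subsection{The cover of the loop space}\label{ssec:cover}

Choose a Hermitian line bundle $\cL\to M$ with connection and with $c_1(\cL)=h$. Let $\wt\Lambda$ be the space of pairs $(\gamma,\theta)\in\Lambda\times\R$ for which the equation
$$
\nabla s=2\pi\sqrt{-1}\,\theta\,s
$$
has a nonzero periodic solution $s$ along $\gamma$. The condition says that $-\theta$ is a lift of the holonomy. Holonomy induces an isomorphism $\pi_1(\Lambda)=\pi_2(M)\to\Z$, so $\wt\Lambda$ is the universal cover of $\Lambda$. Its deck group is generated by $t:\theta\mapsto\theta+1$, and the circle acts on $\wt\Lambda$ without changing $\theta$.

The solutions $s$ form an equivariant line bundle on $\wt\Lambda$, which is nonequivariantly the pullback of $\cL$ by $\ev$. We denote its first Chern class by
$$
H\in H^2_{S^1}(\wt\Lambda).
$$
Multiplying solutions by $e^{2\pi\sqrt{-1}\sigma}$, where $\sigma$ is the loop parameter, shows that $t^*H=H+u$. The constant loops lift to copies $M_l=\{\theta=l\}$ of $M$ for $l\in\Z$, and $H|_{M_l}=h+lu$.

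The bundle $N_1$ descends to a real line bundle on the simply connected manifold $B$, so it is equivariantly trivial. Its descending discs give an equivariant map
\begin{equation}\label{eq:handle}
Y\times[0,1]\to\Lambda
\end{equation}
which sends $Y\times\{\frac12\}$ to $Y_1$ and both ends to constant loops. All other nonconstant critical manifolds have index at least $3$, so an interval $\{\gamma\}\times[0,1]$ represents a generator of $\pi_1(\Lambda)$. Reversing the interval if necessary, we can lift~\eqref{eq:handle} to $\wt\Lambda$ so that it runs from $M_0$ to $M_1$.

This lift determines a lift $\gamma\mapsto(\gamma,\theta_\gamma)$ of $Y_1$. The lifts of $Y_j$ are then
$$
Y_{j,l}=\{(\gamma^j,\,j\theta_\gamma+l)\,:\,\gamma\in Y\},\qquad l\in\Z .
$$
We set $a=H|_{Y_{1,0}}\in H^2(B)$. The class $\pi^*a$ is the pullback of $h$ to $Y$.

\subsection{Equivariant cohomology of the critical manifolds}

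Consider the homogeneous polynomial of degree $d$
$$
R(a,x)=\frac{a^{d+1}-(a-x)^{d+1}}{x}=(d+1)a^d-\dots+(-1)^dx^d .
$$

\begin{lemma}\label{lem:B}
We have $H^*(B)=\Z[a,x]/(a^{d+1},R(a,x))$, and this group is free.
\end{lemma}

\begin{proof}
We first establish the relations. The two ends of~\eqref{eq:handle} are constant along circle orbits, so they define maps $q_0,q_1:B\to M$. Pulling back $H$ by the lift of~\eqref{eq:handle} gives
$$
q_0^*h=a=q_1^*h+x .
$$
In particular $a^{d+1}=0$.

Collapsing the circle orbits at the two ends of $Y\times[0,1]$ produces a $2$-sphere bundle $\Sigma\to B$ with two sections. The composition of~\eqref{eq:handle} with $\ev$ descends to a map $\Sigma\to M$. The pullback $\zeta$ of $h$ has degree $\pm1$ on the fibers, because each fiber represents a generator of $\pi_2(M)$. So $1$ and $\zeta$ form a basis of $H^*(\Sigma)$ over $H^*(B)$. The classes $\zeta-a$ and $\zeta-(a-x)$ vanish on the two sections respectively, and $\Sigma$ is a union of disc bundles around these sections. Hence
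$$
(\zeta-a)(\zeta-a+x)=0 .
$$
When we reduce $\zeta^{d+1}$ using this relation, the coefficient of $\zeta$ is $R(a,x)$. Since $h^{d+1}=0$, we get $R(a,x)=0$.

The even cohomology of $Y$ is generated by $\pi^*a$. The Gysin sequence of $\pi$ then shows that multiplication by $x$ is injective on $H^{\mathrm{odd}}(B)$, which therefore vanishes. It also shows that $a$ and $x$ generate $H^*(B)$. The nonzero Betti numbers of $Y$ equal $1$ and occur in degrees $0,2,\dots,n-2$ and $n+1,n+3,\dots,2n-1$. So the even Betti numbers of $B$ are $1,2,\dots,d,d,\dots,2,1$, with sum $d(d+1)$. The ring in the statement is a free abelian group of the same rank and surjects onto $H^*(B)$. This proves the lemma.
\end{proof}

The circle acts on $Y_j$ by the geodesic flow at speed $j$. Its Borel construction is a circle bundle over $B\times\C P^\infty$ with Euler class $\pm(x-ju)$. This class is not a zero divisor in $H^*(B)[u]$, so
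\begin{equation}\label{eq:Aj}
A_j:=H^*_{S^1}(Y_j)=\Z[a,u]/\big(a^{d+1},R(a,ju)\big),\qquad x=ju .
\end{equation}
A solution $s$ along $\gamma$ gives the solution $\sigma\mapsto s(j\sigma)$ along $\gamma^j$. Therefore
\begin{equation}\label{eq:H}
H|_{Y_{j,l}}=a+lu .
\end{equation}

\section{Homotopy invariance of the length filtration}\label{sec:filtration}

A homotopy equivalence has no reason to respect the lengths of loops. In this section we show that it does respect the induced filtration in cohomology. The argument has three parts:
\begin{itemize}
\item With twisted coefficients, the Thom class of each level determines that of the next level (Proposition~\ref{prop:recursion}).
\item The recursion involves only homotopy invariant operators, so the Thom classes are homotopy invariant (Proposition~\ref{prop:invariance}).
\item Restricting them to triple covers produces homotopy invariant Euler classes (Corollary~\ref{cor:euler}).
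\end{itemize}

\subsection{Thom classes}

Let $\cO=\Z[t^{\pm1}]$, viewed as the local system on $\Lambda$ defined by $\wt\Lambda$, and set
$$
F^j=H^*_{S^1}(\Lambda,\Lambda^{<j};\cO),\qquad j\ge1 .
$$
Thus $F^1$ is the cohomology relative to the constant loops. We compute $F^j$ from those cochains on the Borel construction of $\wt\Lambda$ which are nonzero on only finitely many lifts of each simplex. These cochains form an ideal in the algebra of all cochains, so $H$ and $u$ act on $F^j$. We let $t$ act by moving supports from $Y_{j,l}$ to $Y_{j,l+1}$.

By the Thom isomorphism, the $j$-th level contributes $A_j[t^{\pm1}]$, shifted by $\ind_j$. All these contributions lie in odd degrees, and only finitely many levels contribute in any given degree. We obtain exact sequences
\begin{equation}\label{eq:ses}
0\to F^{j+1}\to F^j\to A_j[t^{\pm1}]\to0 .
\end{equation}
The image of an element of $F^j$ in $A_j[t^{\pm1}]$ will be called its \emph{leading term}. By~\eqref{eq:H}, the operator $H$ acts on $A_jt^l$ as multiplication by $a+lu$. We record three consequences.
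\begin{itemize}
\item In degree $\ind_j$, the group $F^j$ is a free $\cO$-module of rank one. Its generator $U_j$ is the Thom class of $Y_{j,0}$, defined up to sign.
\item $F^j$ is generated by the classes $U_k$ with $k\ge j$ under the operators $H$, $u$, $t^{\pm1}$.
\item Multiplication by $1-t$ is injective on $F^1$ and on each $F^1/F^j$.
\end{itemize}

\begin{proposition}\label{prop:recursion}
For every $j\ge1$ there is a unit $\kappa_j\in\cO$ such that
$$
R(H,ju)\,U_j=\kappa_j\,(1-t)\,U_{j+1}.
$$
\end{proposition}

\begin{proof}
The left hand side has leading term $R(a,ju)=0$ and degree $\ind_{j+1}$. So it equals $c\,U_{j+1}$ for some $c\in\cO$. To find $c$ we forget the circle action and work in
$$
G=H^{jn+1}\big(\Lambda^{\le j+3/2},\Lambda^{\le j-1/2};\cO\big).
$$
There $H$ becomes $\ev^*h$, which we write as $h$, and $u$ becomes $0$. Hence
\begin{equation}\label{eq:noneq}
(d+1)\,h^dU_j=c\,U_{j+1}\quad\text{in }G .
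\end{equation}

Every geodesic loop in $M$ has integer length. In a finite-dimensional model by broken geodesics, $\ev$ is therefore a submersion on the two sublevel sets above and on their boundaries. By Ehresmann's theorem it makes this pair a bundle of pairs over $M$, with fiber $(\Omega^{\le j+3/2},\Omega^{\le j-1/2})$.

By~\eqref{eq:index}, the space $\Omega$ has one cell in each dimension $kn$ and $kn+1$ for $k\ge0$. Its universal cover is homotopy equivalent to $\Omega S^{n+1}$, whose homology in degree $kn$ is $\Z$. The deck group acts trivially on this homology, because $\Omega$ is an H-space. So the boundary map $\cO\to\cO$ from the $(kn+1)$-cell to the $kn$-cell is a unit times $1-t$.

The fiber pair has cells in dimensions $(j-1)n+1$, $jn$, $jn+1$ and $(j+1)n$. In degrees $\le jn+1$, its cohomology with coefficients in $\cO$ therefore consists of $\cO$ in degree $(j-1)n+1$ and $\cO/(1-t)$ in degree $jn+1$. These are generated by the restrictions of $U_j$ and $U_{j+1}$, since the free and based indices agree. The Serre spectral sequence now gives an exact sequence
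$$
0\to\cO\cdot h^dU_j\to G\to\cO/(1-t)\to0,
$$
in which the first term is free of rank one and $U_{j+1}$ maps to a generator of the last.

It follows that $(1-t)U_{j+1}=b\,h^dU_j$ for some $b\in\cO$. On the $j$-th level $U_{j+1}$ vanishes, and $h^dU_j$ restricts to a generator of $H^n(Y)[t^{\pm1}]=\cO/(d+1)$. So $b=(d+1)b'$. On the other hand, projecting~\eqref{eq:noneq} to $\cO/(1-t)$ gives $c=(1-t)c'$. Substituting in~\eqref{eq:noneq}, we find
$$
(d+1)\,h^dU_j=(d+1)\,b'c'\,h^dU_j .
$$
Hence $b'c'=1$, and $c'$ is a unit.
\end{proof}

\subsection{Comparison with the model}

Choose a smooth homotopy equivalence $f:M\to\C P^d$. We mark with $\circ$ the objects attached to $\C P^d$ with its standard metric, and we take $\cL=f^*\cL^\circ$ with the pullback connection. Then $(\gamma,\theta)\mapsto(f\circ\gamma,\theta)$ is an equivariant homotopy equivalence of covers. It preserves constant loops and pulls $H^\circ$ back to $H$. So it induces an isomorphism $f^*:F^{1\circ}\to F^1$ which commutes with $H$, $u$ and $t$. We identify $H^*(B^\circ)$ with $H^*(B)$, and $A_j^\circ$ with $A_j$, using the generators $a$, $x$, $u$.

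\begin{proposition}\label{prop:invariance}
We have $f^*U_j^\circ=\pm U_j$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Both $f^*U_1^\circ$ and $U_1$ generate $F^1$ in degree $1$ over $\cO$, so they differ by a unit $\pm t^m$. Suppose inductively that $f^*U_j^\circ=\pm t^mU_j$ for some $m\in\Z$. We show that $m=0$ and that the same hypothesis holds for $j+1$.

Proposition~\ref{prop:recursion} for $\C P^d$ gives
\begin{equation}\label{eq:induction}
\pm R(H,ju)\,t^mU_j=\kappa_j^\circ\,(1-t)\,f^*U_{j+1}^\circ .
\end{equation}
The left hand side lies in $F^j$. Since $1-t$ is injective on $F^1/F^j$, so does $f^*U^\circ_{j+1}$. The leading term $\pm R(a+mu,ju)\,t^m$ of the left hand side is thus divisible by $1-t$. Setting $t=1$, we get $R(a+mu,ju)=0$ in $A_j$.

By~\eqref{eq:Aj}, the polynomial $R(a+mu,ju)$ is then an integer multiple of $R(a,ju)$. Comparing the coefficients of $a^d$ shows that the two are equal. Comparing those of $a^{d-1}u$ gives $d(d+1)m=0$, so $m=0$.

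Now~\eqref{eq:induction} and Proposition~\ref{prop:recursion} for $M$ give
$$
\pm\kappa_j(1-t)U_{j+1}=\kappa_j^\circ(1-t)f^*U_{j+1}^\circ .
$$
Cancelling $1-t$ completes the induction.
\end{proof}

\subsection{Triple covers}

Let $j=3k$. The subbundle of $N_j$ fixed by $\Z/3\subset S^1$ is the image of $N_k$ under the iteration map. We denote by
$$
e_j\in A_j
$$
the equivariant Euler class of its complement, defined up to sign.

\begin{corollary}\label{cor:euler}
We have $e_j=\pm e_j^\circ$ whenever $3$ divides $j$.
\end{corollary}

\begin{proof}
Let $\Lambda'$ be $\Lambda$ with the circle acting at speed $3$, and define $F'^k$ from $\Lambda'$ as we defined $F^k$ from $\Lambda$. The exact sequences~\eqref{eq:ses} hold for $F'^k$, with quotient $A_{3k}[t^{\pm1}]$. The triple cover of $S^1$ induces a map from the Borel construction of $\wt\Lambda'$ to that of $\wt\Lambda$. Let $H'$ and $U_k'$ be the pullbacks of $H$ and $U_k$. Then $U_k'$ is the Thom class of $Y_{k,0}$, on which $H'$ restricts to $a$. So $F'^k$ is generated by the $U'_l$ with $l\ge k$ under $H'$, $u$, $t^{\pm1}$.

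By Proposition~\ref{prop:invariance} we have $f^*U_k'^\circ=\pm U_k'$. Hence $f^*$ preserves the filtration by the $F'^k$, and it acts as $\pm1$ on the summand $A_{3k}t^0$ of each quotient.

The map $\psi(\gamma,\theta)=(\gamma^3,3\theta)$ is an equivariant map $\wt\Lambda'\to\wt\Lambda$. It preserves the finiteness condition on cochains and commutes with $f$. It multiplies lengths by $3$, and it identifies $\Lambda'$ with the fixed set of $\Z/3$ in $\Lambda$. Moreover $\psi^{-1}(Y_{j,0})=Y_{k,0}$. The fixed set of an equivariant negative disc bundle at $Y_j$ is a negative disc bundle at $Y_k$. Therefore $\psi^*U_j$ lies in $F'^k$ and has leading term $\pm e_j$. The same holds for $\C P^d$, and
$$
f^*\psi^*U_j^\circ=\psi^*f^*U_j^\circ=\pm\psi^*U_j .
$$
Taking leading terms proves the claim.
\end{proof}

\section{Application to the smooth structure}\label{sec:pontryagin}

\subsection{Negative bundles}

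We first express all the classes $e_j$ through a single vector bundle on $B$. For $\gamma\in Y$ and $s\in\R\setminus\Z$, let $\cW^s$ be the space of complex normal $H^1$-vector fields $\xi$ along $\gamma:\R\to M$ such that
$$
\xi(\sigma+1)=e^{2\pi\sqrt{-1}s}\,\xi(\sigma).
$$
The index form $I$ over one period is a Hermitian form on $\cW^s$. All normal Jacobi fields have period $1$, so $I$ is nondegenerate. The negative spectral subspaces therefore form a complex vector bundle over $Y$.

Translation by $\sigma$, multiplied by $e^{-2\pi\sqrt{-1}s\sigma}$, is a circle action on this bundle which covers the geodesic flow. So the bundle descends to a bundle $E_s\to B$. The family $E_s$ is continuous for $0<s<1$, and we denote its isomorphism class by $E$. From the definitions, $E_{s-1}=E_s\otimes\chi$ and $\overline{E_s}=E_{-s}$. Hence
\begin{equation}\label{eq:conj}
\overline E\cong E\otimes\chi .
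\end{equation}

\begin{lemma}\label{lem:E}
The bundle $E$ has rank $n$, and $\pi^*E$ is isomorphic to the pullback of $TM\otimes\C$ to $Y$.
\end{lemma}

\begin{proof}
Let $V\subset T_{\gamma(0)}M$ be the normal space to $\gamma$. The fields vanishing at $0$ form a subspace $\cW_0\subset\cW^s$ of codimension $n-1$, on which $I$ has index $1$. So $I$ has index at most $n$ on $\cW^s$. The negative line $\ell\subset\cW_0$ is the complexification of a real line bundle over $Y$, hence trivial. The kernel $K$ of $I|_{\cW_0}$ consists of the fields which restrict on $[0,1]$ to a Jacobi field $J$ with $J(0)=0$. The map $J\mapsto J'(0)$ identifies $K$ with $V\otimes\C$.

Since $J'(1)=J'(0)$, integration by parts gives, for $\xi\in\cW^s$,
$$
I(J,\xi)=\langle J'(0),\xi(1)-\xi(0)\rangle=\big\langle J'(0),(e^{2\pi\sqrt{-1}s}-1)\,\xi(0)\big\rangle .
$$
We can therefore choose a linear map $w:K\to\cW^s$, continuous in $\gamma$, with $I(J,w(J))=|J'(0)|^2$. For $\eta\in\ell$, $J\in K$ and $\xi=\eta+J-\delta\,w(J)$ with $\delta>0$, we have
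$$
I(\xi,\xi)=I(\eta,\eta)-2\delta\,|J'(0)|^2-2\delta\,\mathrm{Re}\,I(\eta,w(J))+\delta^2I(w(J),w(J)).
$$
For small $\delta$ this is negative definite in $(\eta,J)$, uniformly in $\gamma$. These fields $\xi$ thus form a negative subbundle of the maximal possible rank $n$, which projects isomorphically onto $\pi^*E$. So $\pi^*E\cong\C\oplus(V\otimes\C)$, and this is the pullback of $TM\otimes\C$.
\end{proof}

Let $\rho_1,\dots,\rho_n$ be the Chern roots of $E$. By~\eqref{eq:conj}, the collection of the $\rho_\nu+x/2$ is invariant under change of sign. We can therefore write
\begin{equation}\label{eq:Q}
Q(z):=\prod_{\nu=1}^n\Big(z+\rho_\nu+\frac x2\Big)=z^n+\sum_{k=1}^{d}Q_k\,z^{n-2k},\qquad Q_k\in H^{4k}\big(B;\Z[\tfrac12]\big).
\end{equation}

\begin{lemma}\label{lem:product}
Let $j=3^r$ with $r\ge1$, and let $T_j$ be the set of integers $0<m<j/2$ not divisible by $3$. Then, in $A_j[\frac12]$,
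$$
e_j=\pm\prod_{m\in T_j}Q\Big(\big(m-\tfrac j2\big)u\Big).
$$
\end{lemma}

\begin{proof}
Tangential fields contribute no negative directions. A normal field along $\gamma^j$ is a $j$-periodic field along $\gamma$, and we decompose it into eigenvectors of the translation by $1$. As $j$ is odd, this splits $N_j$ into $N_1$ and the real bundles underlying the negative bundles of $\cW^{m/j}$ for $0<m<j/2$. The summands not fixed by $\Z/3$ are those with $m\in T_j$. An element $\tau\in S^1$ acts as translation by $j\tau$, so the $m$-th summand is equivariantly $E\otimes\chi^m$. Its Euler class is $\prod_\nu(\rho_\nu+mu)$. Since $x=ju$, this equals $Q((m-\frac j2)u)$.
\end{proof}

\subsection{Pontryagin classes}

\begin{theorem}\label{thm:pontryagin}
If $M$ is a Zoll manifold modelled on $\C P^d$, then $p(M)=(1+h^2)^{d+1}$.
\end{theorem}

\begin{proof}
We may assume $d\ge2$. By Corollary~\ref{cor:euler} and Lemma~\ref{lem:product}, the polynomials $Q$ and $Q^\circ$ satisfy the hypothesis of Lemma~\ref{lem:3adic} in the appendix. Hence $Q_k=Q_k^\circ$ for $2k<d$.

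We pull this identity back to $Y$, where $x$ becomes $0$ and $a$ becomes $h$. By Lemma~\ref{lem:E}, the class $\pi^*Q_k$ is the pullback of $(-1)^kp_k(M)$, and likewise for $\C P^d$. For $2k<d$ the map $H^{4k}(M)\to H^{4k}(Y)$ is an isomorphism of infinite cyclic groups. So $p_k(M)=f^*p_k(\C P^d)$ in this range.

Only the case $2k=d$ remains. Orient $M$ so that $f$ has degree one. Then $M$ and $\C P^d$ have the same signature. The coefficient of $p_k$ in the Hirzebruch polynomial $L_k$ is nonzero, so the signature theorem gives $p_k(M)=f^*p_k(\C P^d)$ here too.
\end{proof}

\subsection{Besse's question}

\begin{theorem}\label{thm:Besse}
(i) For each $d\ge3$ there are finitely many diffeomorphism types of Zoll manifolds modelled on $\C P^d$.

(ii) A Zoll manifold of dimension $6$ is diffeomorphic to $S^6$, $\R P^6$ or $\C P^3$.
\end{theorem}

\begin{proof}
(i) By surgery theory, the homotopy type and the rational Pontryagin classes determine a closed simply connected smooth manifold of dimension $\ge5$ up to finitely many possibilities, see~\cite[\S13]{Sullivan}. We conclude by Theorems~\ref{thm:BS} and~\ref{thm:pontryagin}.

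(ii) The possible models are $\R P^6$, $S^6$ and $\C P^3$. The first case is part of Theorem~\ref{thm:BS}. In the second case $M$ is a homotopy sphere, and there are no exotic spheres in dimension $6$~\cite{KM}. In the third case $M$ is spin, being homotopy equivalent to $\C P^3$. By Wall~\cite{Wall}, a closed simply connected spin $6$-manifold with torsion-free homology is determined up to diffeomorphism by its cohomology ring together with $p_1$. By Theorem~\ref{thm:pontryagin}, these agree with those of $\C P^3$.
\end{proof}

\begin{remark}
The hypothesis that the model is $\C P^d$ enters in two essential ways. The loop space has an infinite cyclic cover carrying the class $H$, and the negative bundle of a prime geodesic has rank one. For $\H P^d$ with $d\ge2$ and for $\Oct P^2$, the loop space is simply connected. The negative bundle then has rank $3$ or $7$, and it may have Pontryagin classes of its own. We do not know whether Theorem~\ref{thm:pontryagin} has an analogue for these models.
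\end{remark}

\appendix

\section{A $3$-adic computation}\label{app:3adic}

In this appendix we prove the algebraic statement used for Theorem~\ref{thm:pontryagin}. We work over the ring $\Z_{(3)}$ of integers localized at $3$, and we keep the notation $R$, $A_j$, $T_j$. The prime $3$ is convenient because the sums in the next lemma have the same valuation for every exponent.

\begin{lemma}\label{lem:sum}
Let $j=3^r$ with $r\ge1$, and let $k\ge1$. Then $S=\sum_{m\in T_j}(m-\frac j2)^{-2k}$ has $3$-adic valuation $r-1$.
\end{lemma}

\begin{proof}
It suffices to compute $S$ modulo $j$. The set $T_j$ represents $(\Z/j)^\times/\{\pm1\}$. This group is cyclic of order $3^{r-1}$, generated by $4^{-1}$. With $b=4^{2k}$ we therefore have
$$
S\equiv\sum_{l=0}^{3^{r-1}-1}b^l=\frac{b^{3^{r-1}}-1}{b-1}\pmod{3^r}.
$$
If $b\equiv1\pmod3$, then $1+b+b^2\equiv3\pmod9$. So cubing $b$ raises the valuation of $b-1$ by exactly one, and the quotient has valuation $r-1$.
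\end{proof}

\begin{lemma}\label{lem:3adic}
Let $Q$ and $Q^\circ$ be polynomials of the form~\eqref{eq:Q}, with coefficients $Q_k,Q_k^\circ\in H^{4k}(B;\Z_{(3)})$. Suppose that for every $j=3^r$ with $r\ge1$ we have
$$
\prod_{m\in T_j}Q\Big(\big(m-\tfrac j2\big)u\Big)=\pm\prod_{m\in T_j}Q^\circ\Big(\big(m-\tfrac j2\big)u\Big)\quad\text{in }A_j\otimes\Z_{(3)} .
$$
Then $Q_k=Q_k^\circ$ whenever $2k<d$.
\end{lemma}

\begin{proof}
Represent $Q_l$ and $Q_l^\circ$ by homogeneous polynomials of degree $2l$ in $\Z_{(3)}[a,x]$. For $2l<d$ these representatives are unique by Lemma~\ref{lem:B}. Let $2k<d$, and assume inductively that $Q_l=Q_l^\circ$ for $l<k$. Put
$$
D(\alpha)=Q_k(\alpha,1)-Q_k^\circ(\alpha,1)\in\Z_{(3)}[\alpha].
$$
This polynomial has degree at most $2k$ and does not depend on $j$. We must show that it is zero.

Fix $j$ and write $z_m=m-\frac j2$, which is a unit in $\Z_{(3)}$. We substitute
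$$
u=1,\qquad x=j,\qquad a=j\alpha
$$
in the hypothesis, and divide by $\prod_mz_m^n$. The factors on the left become
$$
P_m=1+\sum_{l=1}^dj^{2l}\,Q_l(\alpha,1)\,z_m^{-2l},
$$
and we define $P_m^\circ$ in the same way. By~\eqref{eq:Aj} there are polynomials $g_1,g_2$ over $\Z_{(3)}$ such that
\begin{equation}\label{eq:poly}
\prod_mP_m\mp\prod_mP_m^\circ=j^d\,g_1(j\alpha)\,R(\alpha,1)+j^{d+1}\,g_2(j\alpha)\,\alpha^{d+1}
\end{equation}
in $\Z_{(3)}[\alpha]$. Both products are $1$ modulo $3$, so the sign on the left is a minus sign.

We now reduce~\eqref{eq:poly} modulo $j^{2k+2}$. We have $P_m^\circ\equiv1\pmod{j^2}$ and
$$
P_m\equiv P_m^\circ+j^{2k}D(\alpha)\,z_m^{-2k}\pmod{j^{2k+2}}.
$$
So the left hand side becomes $j^{2k}S\,D(\alpha)$, with $S$ as in Lemma~\ref{lem:sum}. Since $d\ge2k+1$, the right hand side becomes $c\,R(\alpha,1)$ for a constant $c\in\Z_{(3)}$. Thus
$$
j^{2k}S\,D(\alpha)\equiv c\,R(\alpha,1)\pmod{j^{2k+2}}.
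$$
The coefficient of $\alpha^d$ is zero on the left and $(d+1)c$ on the right. Hence $(d+1)c\equiv0\pmod{j^{2k+2}}$, and therefore
$$
(d+1)\,S\,D(\alpha)\equiv0\pmod{j^2}.
$$
By Lemma~\ref{lem:sum}, the polynomial $(d+1)D$ is divisible by $3^{r+1}$. This holds for every $r$, so $D=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPS} S.~Bai, D.~Pomerleano, P.~Seidel. $P$-adic Gamma classes and overconvergent Frobenius structures for quantum connections. Preprint, 2025.

\bibitem{Besse} A.~L. Besse. \emph{Manifolds all of whose geodesics are closed}. Springer, 1978.

\bibitem{Bott56} R.~Bott. On the iteration of closed geodesics and the Sturm intersection theory. \emph{Comm. Pure Appl. Math.} 9 (1956).

\bibitem{CM} M.~\v{C}adek, Z.~Moravec. Loop homology of quaternionic projective spaces. Preprint, 2010.

\bibitem{CHO} K.~Cieliebak, N.~Hingston, A.~Oancea. Poincar\'e duality for loop spaces. \emph{Compos. Math.} 161 (2025).

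\bibitem{COS} K.~Cieliebak, A.~Oancea, E.~Shelukhin. Resonances and string point invertibility for compact rank one symmetric spaces. arXiv:2608.04691.

\bibitem{CJ} R.~L. Cohen, J.~D.~S. Jones. A homotopy theoretic realization of string topology. \emph{Math. Ann.} 324 (2002).

\bibitem{CKS} R.~L. Cohen, J.~R. Klein, D.~Sullivan. The homotopy invariance of the string topology loop product and string bracket. \emph{J. Topol.} 1 (2008).

\bibitem{Givental} A.~B. Givental. Homological geometry I. Projective hypersurfaces. \emph{Selecta Math.} 1 (1995).

\bibitem{GH} M.~Goresky, N.~Hingston. Loop products and closed geodesics. \emph{Duke Math. J.} 150 (2009).

\bibitem{Hepworth} R.~Hepworth. String topology for complex projective spaces. Preprint, 2009.

\bibitem{Hingston} N.~Hingston. Equivariant Morse theory and closed geodesics. \emph{J. Differential Geom.} 19 (1984).

\bibitem{Hsiang} W.-C. Hsiang. A note on free differentiable actions of $S^1$ and $S^3$ on homotopy spheres. \emph{Ann. of Math.} 83 (1966).

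\bibitem{Kadeishvili} T.~V. Kadeishvili. The structure of the $A(\infty)$-algebra, and the Hochschild and Harrison cohomologies. \emph{Trudy Tbiliss. Mat. Inst. Razmadze} 91 (1988).

\bibitem{KM} M.~Kervaire, J.~Milnor. Groups of homotopy spheres I. \emph{Ann. of Math.} 77 (1963).

\bibitem{KS} L.~Kramer, S.~Stolz. A diffeomorphism classification of manifolds which are like projective planes. \emph{J. Differential Geom.} 77 (2007).

\bibitem{LO} J.~Latschev, A.~Oancea. BV bialgebra structures in Floer theory and string topology. arXiv preprint, 2024.

\bibitem{McKay} B.~McKay. The Blaschke conjecture and great circle fibrations of spheres. \emph{Amer. J. Math.} 126 (2004).

\bibitem{Reznikov} A.~G. Reznikov. The weak Blaschke conjecture for $\C P^n$. \emph{Proc. Amer. Math. Soc.} 117 (1993).

\bibitem{Sullivan} D.~Sullivan. Infinitesimal computations in topology. \emph{Publ. Math. IH\'ES} 47 (1977).

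\bibitem{Uebele} P.~Uebele. Periodic Reeb flows and products in symplectic homology. \emph{J. Symplectic Geom.} 17 (2019).

\bibitem{Wall} C.~T.~C. Wall. Classification problems in differential topology V. On certain $6$-manifolds. \emph{Invent. Math.} 1 (1966).

\bibitem{Yang} C.~T. Yang. Any Blaschke manifold of the homotopy type of $\C P^n$ has the right volume. \emph{Pacific J. Math.} 151 (1991).

\end{thebibliography}

\end{document}
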